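\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\anc}{\mathit{anc}}
\newcommand{\sep}{\mathit{sep}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\dectree}{\mathcal{T}}

\begin{document}

\title{\bf Near-Optimal SCC-Trees: Approximating Cycle Rank and Treedepth as Well as Balanced Separators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the problem of finding an SCC-tree of minimum height $h$ in a directed graph with $n$ vertices. This height governs the space and query time of a known fault-tolerant strong connectivity oracle. It equals the cycle rank plus one, and for undirected graphs it is the treedepth. The standard approach, recursive separation, approximates $h$ within $O(\log n)$ times the ratio available for balanced separators.

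We remove the factor $\log n$: every bicriteria $\alpha$-approximation for balanced vertex separators yields an $O(\alpha)$-approximation for $h$, even with vertex costs. This gives a polynomial-time $O(\sqrt{\log h})$-approximation for cycle rank and treedepth, and a constant-factor approximation in time $2^{O(h)}n^{O(1)}$. It also gives polynomial-time constant-factor approximations for the treedepth of planar and minor-free graphs, and for binary search in trees with nonuniform query costs.

The main step is a rounding theorem. Any probability distribution over SCC-trees can be replaced by a single tree in which every vertex has depth at most a constant times its expected depth.
\end{abstract}

\section{Introduction}
\label{sec:intro}

A basic way to decompose a digraph is to delete a vertex, compute the strongly connected components (SCCs) of what remains, and repeat inside each of them. \L{}\k{a}cki~\cite{Lac13} used the resulting tree to maintain SCCs under edge deletions. Georgiadis, Kosinas and Tsokaktsis~\cite{GKT23} used it to answer strong connectivity queries under two vertex failures. From a tree of height $H$ they obtain an oracle with $O(nH)$ space and $O(H)$ query time.

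The quality of such a data structure depends on which vertices are deleted. Several selection heuristics are compared in~\cite{GKT23}, and their heights can differ by an order of magnitude on the same input. In this work we ask how close to the optimum an efficient algorithm can provably get.

\begin{definition}[SCC-tree]
\label{def:tree}
An SCC-tree of a strongly connected digraph $G$ consists of a root $r\in V(G)$ and, as its subtrees, an SCC-tree of each SCC of $G-r$. For a general digraph we take one tree per S\mbox{C}C, and use the same name for the forest. Given positive integer vertex costs $c$, the \emph{depth} of a vertex is the total cost of its ancestors, itself included. The \emph{height} is the maximum depth, and $h$ denotes the minimum height of an SCC-tree of $G$.
\end{definition}

All costs are $1$ unless we say otherwise. In that case $h-1$ is the \emph{cycle rank} of a loopless digraph, introduced by Eggan~\cite{Egg63}. We regard an undirected graph as a symmetric digraph. Then $h$ is its \emph{treedepth}, also known as the minimum elimination tree height or the vertex ranking number.

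\subsection{Related work}

\paragraph*{Approximation algorithms.}
Computing $h$ is NP-hard~\cite{Gru12}, and so is approximating treedepth within a factor $1.0003$~\cite{BNS25}. Bodlaender, Gilbert, Hafsteinsson and Kloks~\cite{BGHK95} obtained an $O(\log^2 n)$-approximation for treedepth by recursively removing balanced separators. The separator algorithm of Feige, Hajiaghayi and Lee~\cite{FHL08} improves this to $O(\log n\sqrt{\log h})$, and to $O(\log n)$ on minor-free graphs. Gruber~\cite{Gru12} obtained $O(\log^{3/2}n)$ for cycle rank in the same way, and the directed separators of Anand, Lee, Li and Saranurak~\cite{ALLS25} refine this to $O(\log n\sqrt{\log h})$. For treedepth there is also an $O(h\log^{3/2}h)$-approximation, due to Czerwi\'nski, Nadara and Pilipczuk~\cite{CNP21}. To the best of our knowledge, these are the best previous ratios.

The recursive algorithms compare each separator with $h$, and so they lose a factor equal to the depth of the recursion. That comparison cannot give a ratio of $o(\log n)$: a path has separators of size one and treedepth $\Theta(\log n)$. For the related parameters cutwidth and pathwidth, Bansal, Katzelnick and Schwartz~\cite{BKS24} improved on plain recursion and reached the ratio $\log^{1+o(1)}n$.

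\paragraph*{Parameterized algorithms.}
Treedepth can be computed exactly in time $2^{O(h^2)}n$~\cite{RRSS14,NPS22}. We know of no earlier constant-factor approximation that runs in time $2^{o(h^2)}n^{O(1)}$. For cycle rank, Kim, Kwon and Lee~\cite{KKL26} gave a fixed-parameter algorithm on semi-complete digraphs.

\paragraph*{Searching in graphs.}
An SCC-tree is also a strategy for locating a hidden target. A query to $v$ costs $c(v)$, and it either confirms that $v$ is the target or reveals the component in which the target lies. The height is the worst-case cost of the strategy. On trees with arbitrary costs, Dereniowski, Kosowski, Uzna\'nski and Zou~\cite{DKUZ17} gave a quasi-polynomial approximation scheme and a polynomial-time $O(\sqrt{\log n})$-approximation.

The \emph{average} cost is better understood. Charikar and Chatziafratis~\cite{CC17} showed that recursive cutting loses only a constant factor for the analogous objective in hierarchical clustering. Szyfelbein~\cite{Szy25} obtained an $O(\sqrt{\log n})$-approximation for average-case search in undirected graphs.

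\subsection{Our contribution}

We show that the height can be approximated as well as balanced separators can. Informally, an \emph{$\alpha$-separator routine} receives a strongly connected induced subgraph with vertex weights, and returns a balanced vertex separator whose cost is within a factor $\alpha$ of the optimum. It may lose a constant in the balance. The precise notion is Definition~\ref{def:routine}.

\begin{theorem}
\label{thm:main}
Let $G$ be a digraph with vertex costs, and suppose that an $\alpha$-separator routine for $G$ is available. An SCC-tree of $G$ of height $O(\alpha h)$ can be computed deterministically, with polynomially many calls to the routine and polynomial additional time.
\end{theorem}

Known separator algorithms then give the following results. The algorithms in these corollaries may be randomized, in which case they succeed with high probability.

\begin{corollary}
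\label{cor:general}
Cycle rank and treedepth have polynomial-time $O(\sqrt{\log h})$-approximation algorithms. With arbitrary vertex costs, $h$ has a polynomial-time $O(\sqrt{\log n})$-approximation algorithm.
\end{corollary}

\begin{corollary}
\label{cor:fpt}
Cycle rank and treedepth can be approximated within an absolute constant factor in time $2^{O(h)}n^{O(1)}$.
\end{corollary}

\begin{corollary}
\label{cor:classes}
There are polynomial-time constant-factor approximation algorithms for $h$ on (i) undirected graphs that exclude a fixed minor, (ii) digraphs whose underlying graph has bounded treewidth, and (iii) undirected trees with arbitrary vertex costs.
\end{corollary}

In particular, the oracle of~\cite{GKT23} can be built in polynomial time with $O(nh\sqrt{\log h})$ space and $O(h\sqrt{\log h})$ query time, where $h$ is the optimal height for the given input.

The proof of Theorem~\ref{thm:main} has three steps. First, for any vertex weights, recursive separation approximates the minimum weighted \emph{average} depth within $O(\alpha)$. This is the charging argument of~\cite{CC17,Szy25}, applied to digraphs. Second, the standard multiplicative weights method~\cite{AHK12} produces a list of trees over which every vertex has mean depth $O(\alpha h)$. Each tree in the list may still be deep somewhere. The third step, which is the new one, merges the list into a single tree.

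\begin{theorem}
\label{thm:round}
Let $\dectree_1,\ldots,\dectree_N$ be SCC-trees of a digraph $G$ with vertex costs, and let $d_i(v)$ be the depth of $v$ in $\dectree_i$. One can compute in deterministic polynomial time an SCC-tree of $G$ in which every vertex $v$ has depth at most
\[
688\cdot\frac1N\sum_{i=1}^N d_i(v).
\]
\end{theorem}

Thus randomization helps a graph search strategy by at most a constant factor, for all targets simultaneously. The closest earlier statement that we know is the factor-two rounding of a linear program for search trees, in the case where $G$ is an undirected tree with unit costs; see~\cite{SKZ25}.

\section{Preliminaries}
\label{sec:prelim}

Let $G=(V,E)$ be a digraph with $n\ge2$ vertices and costs $c:V\to\mathbb{Z}_{\ge1}$. For a function $f$ on vertices we write $f(X)=\sum_{v\in X}f(v)$, and for a real $a$ we write $a^+=\max\{a,0\}$. Logarithms are in base two. By the SCCs of a set $X\subseteq V$ we mean the vertex sets of the SCCs of $G[X]$. We call $X$ strongly connected if $G[X]$ is.

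\paragraph*{Orderings.}
It is convenient to describe trees by orderings. An ordering $\pi$ of a superset of $X$ defines an SCC-tree $\dectree_\pi(X)$ of $G[X]$: whenever a root has to be chosen, take the first candidate in $\pi$. Every SCC-tree arises in this way, by listing its vertices from the top down.

We denote by $S_u$ the vertex set of the subtree of $u$ in the tree under discussion. We denote by $\anc_\pi^X(v)$ the set of ancestors of $v$ in $\dectree_\pi(X)$, including $v$, and we let $d_\pi^X(v)=c(\anc_\pi^X(v))$. The superscript is omitted when $X=V$. A set is \emph{ancestor-closed} if it contains all ancestors of its vertices.

\begin{observation}
\label{obs:basic}
Let $X\subseteq V$, and let $\pi$ be an ordering of a superset of $X$.
\begin{enumerate}
\item[(a)] If $Z$ is ancestor-closed in $\dectree_\pi(X)$, then the SCCs of $X\setminus Z$ are the sets $S_u$, where $u$ ranges over the roots of $\dectree_\pi(X)-Z$.
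\item[(b)] If $v\in P\subseteq X$, then $\anc_\pi^P(v)\subseteq\anc_\pi^X(v)\cap P$.
\item[(c)] If $Z$ is an initial segment of $X$ in $\pi$, and $v$ lies in the SCC $P$ of $X\setminus Z$, then $\anc_\pi^X(v)\subseteq Z\cup\anc_\pi^P(v)$.
\end{enumerate}
\end{observation}

\begin{proof}
For (a), delete the vertices of $Z$ from the top down. Deleting $u$ replaces the SCC $S_u$ by the sets of its children and leaves the other SCCs unchanged.

The vertices of $X$ that precede a vertex $u$ form an ancestor-closed set. Hence, by (a), $u\in\anc_\pi^X(v)$ if and only if some strongly connected subset of $X$ contains $v$ and has $u$ as its first vertex. This gives (b). If moreover $u\notin Z$ in the setting of (c), then that subset avoids $Z$ and is contained in $P$. This gives (c).
\end{proof}

\paragraph*{Balanced separators.}
Let $w$ assign positive weights to the vertices of $X$. A set $Z\subseteq X$ is a \emph{$\beta$-balanced separator} if every SCC of $X\setminus Z$ has weight at most $\beta\,w(X)$. Let $\sep_\beta(X,w)$ be the minimum cost of such a set.

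\begin{definition}
\label{def:routine}
Fix constants $\beta,\gamma\in(0,1)$, and let $\alpha\ge1$. An \emph{$\alpha$-separator routine} for $G$ receives a strongly connected set $X\subseteq V$ and weights $w:X\to\{1,\ldots,2n\}$. It returns a $\beta$-balanced separator of cost at most $\alpha\cdot\sep_\gamma(X,w)$.
\end{definition}

\begin{observation}
\label{obs:sep}
For all nonempty $X$ and all $w$, we have $\sep_\gamma(X,w)\le h/\gamma$.
\end{observation}

\begin{proof}
By Observation~\ref{obs:basic}(b), $G[X]$ has an SCC-tree of height at most $h$. The vertices $u$ with $w(S_u)>\gamma\,w(X)$ form an ancestor-closed set, which is a union of at most $1/\gamma$ root paths. This set is $\gamma$-balanced by Observation~\ref{obs:basic}(a).
\end{proof}

\section{Merging decomposition trees}
\label{sec:round}

In this section we prove Theorem~\ref{thm:round}. Let $\Pi$ be a list of $N$ orderings that describe the given trees. All probabilities and expectations refer to a uniformly random entry $\pi$ of $\Pi$, so they can be computed exactly. For $v\in X\subseteq V$ define
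\[
\Phi_X(v)=\Ex\big[d_\pi^X(v)\big].
\]
We will delete vertices and recurse on the resulting pieces. When $v$ passes from a set $X$ to a piece $P$, we charge the cost of its new ancestors to the decrease $\Phi_X(v)-\Phi_P(v)$. The difficulty is that this charge has to succeed for every vertex.

\subsection{Shared measures}

Fix a strongly connected set $X$. For $u,v\in X$ let
\[
x_v(u)=c(u)\cdot\Pr\big[u\in\anc_\pi^X(v)\big].
\]
The function $x_v$ records where the ancestors of $v$ lie, and $x_v(X)=\Phi_X(v)$.

\begin{definition}
A \emph{measure of mass $\tau$} is a function $\mu:X\to\mathbb{R}_{\ge0}$ with $\mu(X)=\tau$. A vertex $v\in X$ \emph{shares} $\mu$ if
\[
\sum_{u\in X}\big(\mu(u)-x_v(u)\big)^+\le\frac{\tau}{4}.
\]
\end{definition}

A vertex that shares $\mu$ can afford new ancestors of cost $O(\tau)$, provided that it gets separated from half of $\mu$.

\begin{observation}
\label{obs:share}
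Suppose that $v$ shares a measure $\mu$ of mass $\tau$. Then $\Phi_X(v)\ge3\tau/4$. If in addition $v\in P\subseteq X$ and $\mu(P)\le\tau/2$, then $\Phi_X(v)-\Phi_P(v)\ge\tau/4$.
\end{observation}

\begin{proof}
For every $Y\subseteq X$ we have $x_v(Y)\ge\mu(Y)-\tau/4$. Taking $Y=X$ gives the first claim. By Observation~\ref{obs:basic}(b), $\Phi_P(v)\le x_v(P)$. Hence $\Phi_X(v)-\Phi_P(v)\ge x_v(X\setminus P)\ge\tau/2-\tau/4$.
\end{proof}

A measure of mass $\tau$ need not have a balanced separator of cost $O(\tau)$. The next lemma provides a substitute. After a deletion of cost $O(\tau)$, each remaining vertex is either separated from half of $\mu$, or shares a new measure of twice the mass. The new measure is the same for all vertices of the second kind.

\begin{lemma}
\label{lem:double}
Given a measure $\mu$ of mass $\tau>0$, one can compute in polynomial time disjoint sets $Z,B\subseteq X$ with the following properties.
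\begin{enumerate}
\item[(i)] $c(Z)\le86\tau$.
\item[(ii)] Every SCC $P$ of $X\setminus Z$ is either contained in $B$, or is disjoint from $B$ and has $\mu(P)\le\tau/2$.
\item[(iii)] If $B\ne\emptyset$, the algorithm also returns a measure $\mu'$ of mass $2\tau$ that every vertex of $B$ shares.
\end{enumerate}
\end{lemma}

\begin{proof}
In $\dectree_\pi(X)$, the vertices $u$ with $\mu(S_u)>\tau/2$ form a path $u_1,u_2,\ldots$ that starts at the root. We call it the \emph{heavy path} of $\pi$. If some heavy path has cost at most $2\tau$, we return its vertex set as $Z$, together with $B=\emptyset$. Property (ii) then follows from Observation~\ref{obs:basic}(a).

So assume that every heavy path has cost greater than $2\tau$. For each $\pi$, let $j$ be the first index with $c(u_1)+\cdots+c(u_j)>2\tau$, and set
\[
Z_\pi=\{u_1,\ldots,u_{j-1}\},\qquad K_\pi=S_{u_j}.
\]
Then $c(Z_\pi)\le2\tau$, the set $K_\pi$ is an SCC of $X\setminus Z_\pi$, and $\mu(K_\pi)>\tau/2$.

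\medskip\noindent\emph{The new measure.}
Let $\lambda_\pi$ be equal to $c$ on $Z_\pi$, to $2\tau-c(Z_\pi)$ on $u_j$, and to zero elsewhere. It has mass $2\tau$ and satisfies $0\le\lambda_\pi\le c$. Define $\mu'=\Ex[\lambda_\pi]$. If $v\in K_\pi$, then all of $u_1,\ldots,u_j$ are ancestors of $v$. Therefore
$\mu'(u)-x_v(u)\le\Ex\big[\lambda_\pi(u)\cdot\mathbf{1}[v\notin K_\pi]\big]$
for every $u$, and summing over $u$ gives
\begin{equation}
\label{eq:share}
\sum_{u\in X}\big(\mu'(u)-x_v(u)\big)^+\le2\tau\cdot\Pr[v\notin K_\pi].
\end{equation}
So $v$ shares $\mu'$ whenever $\Pr[v\notin K_\pi]\le1/4$.

\medskip\noindent\emph{Separating the vertices that usually lie in $K_\pi$.}
We use threshold rounding, once in each direction. Let $R_\pi$ be the set of vertices reachable from $K_\pi$ in $G[X\setminus Z_\pi]$, and let $R'_\pi$ be the set of vertices that reach $K_\pi$ in that graph. Thus $K_\pi=R_\pi\cap R'_\pi$. For $v\in X$ define
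\[
a(v)=\Pr[v\notin R_\pi],\qquad a'(v)=\Pr[v\notin R'_\pi],\qquad z(v)=\Pr[v\in Z_\pi].
\]
If $(u,v)$ is an edge of $G[X]$ and $u\in R_\pi$, then $v\in R_\pi\cup Z_\pi$. Since $R_\pi$ and $Z_\pi$ are disjoint, this gives $a(v)-z(v)\le a(u)$. For a threshold $\theta$, let
\[
L=\{v\in X: a(v)\le\theta\},\qquad F=\{v\in X: a(v)-z(v)\le\theta<a(v)\}.
\]
Then every edge of $G[X]$ that leaves $L$ ends in $F$. If $\theta$ is uniform in $[1/16,1/8]$, the average value of $c(F)$ is at most
\[
16\sum_{v\in X}c(v)z(v)=16\,\Ex[c(Z_\pi)]\le32\tau .
\]
There are only $O(n)$ distinct choices of $F$, so we can find and fix a $\theta\in[1/16,1/8]$ with $c(F)\le32\tau$.

The same argument in the reverse digraph gives a threshold $\theta'\in[1/16,1/8]$, the set $L'=\{v\in X:a'(v)\le\theta'\}$, and a set $F'$ with $c(F')\le32\tau$, such that every edge of $G[X]$ that enters $L'$ starts in $F'$. Put $B_0=L\cap L'$. We have
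\begin{align}
\Pr[v\notin K_\pi]&\le a(v)+a'(v)\le1/4 &&\text{for } v\in B_0, \label{eq:in}\\
\Pr[v\notin K_\pi]&\ge\max\{a(v),a'(v)\}>1/16 &&\text{for } v\in X\setminus B_0. \label{eq:out}
\end{align}

\medskip\noindent\emph{Breaking up the other vertices.}
Let $Y_0=X\setminus B_0$. By~\eqref{eq:out}, every $Y\subseteq Y_0$ satisfies $\Ex[\mu(Y\cap K_\pi)]\le\frac{15}{16}\mu(Y)$. Hence we can greedily choose $\pi_1,\ldots,\pi_{11}$ from $\Pi$ so that the sets $Y_i=Y_{i-1}\cap K_{\pi_i}$ satisfy $\mu(Y_i)\le\frac{15}{16}\mu(Y_{i-1})$. In particular,
\[
\mu(Y_{11})\le(15/16)^{11}\,\tau<\tau/2 .
\]
We return $\mu'$ and the sets
\[
Z=F\cup F'\cup Z_{\pi_1}\cup\cdots\cup Z_{\pi_{11}},\qquad B=B_0\setminus Z.
\]

Property (i) holds since $32+32+11\cdot2=86$. Property (iii) follows from~\eqref{eq:share} and~\eqref{eq:in}. For (ii), let $P$ be an SCC of $X\setminus Z$. As $P$ avoids $F$, it is contained in $L$ or disjoint from $L$. The same holds for $L'$. So either $P\subseteq B$ or $P\subseteq Y_0$.

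Suppose that $P\subseteq Y_0$. As $P$ avoids $Z_{\pi_i}$, it is contained in $K_{\pi_i}$ or disjoint from it, for each $i$. If it is disjoint from some $K_{\pi_i}$, then $\mu(P)\le\tau-\mu(K_{\pi_i})<\tau/2$. Otherwise $P\subseteq Y_{11}$, and again $\mu(P)<\tau/2$.
\end{proof}

\subsection{Building the tree}

The following procedure computes an ordering $\rho$ of a strongly connected set $X$.

\begin{enumerate}
\item Let $A_0=X$, and let $\mu_0(u)$ be the probability that $u$ is the root of $\dectree_\pi(X)$. This measure has mass $1$.
\item For $i=0,1,\ldots$, as long as $A_i\neq\emptyset$, apply Lemma~\ref{lem:double} to the measure $\mu_i$ of mass $2^i$. The lemma is always applied in the whole set $X$. Let $Z_i$ and $B_i$ be the sets that it returns, and let $\mu_{i+1}$ be the new measure if $B_i\ne\emptyset$. Set
\[
D_i=A_i\cap Z_i,\qquad A_{i+1}=A_i\cap B_i.
\]
The SCCs of $A_i\setminus D_i$ that are not contained in $A_{i+1}$ are the \emph{pieces of round $i$}.
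\item List the vertices of $D_0$, then those of $D_1$, and so on. After them list all pieces, each ordered by a recursive call.
\end{enumerate}

\begin{lemma}
\label{lem:round}
The procedure terminates, and $d_\rho^X(v)\le688\,\Phi_X(v)$ for every $v\in X$.
\end{lemma}

\begin{proof}
The root is an ancestor of every vertex and has cost at least $1$. So $x_v\ge\mu_0$ for all $v\in X$. Together with Lemma~\ref{lem:double}(iii), this shows that every vertex of $A_i$ shares $\mu_i$, for all $i$. If $v\in A_i$, Observation~\ref{obs:share} gives $\frac34\cdot2^i\le\Phi_X(v)\le c(V)$. Hence there are $O(\log c(V))$ rounds.

Each SCC of $A_i\setminus D_i$ lies in an SCC of $X\setminus Z_i$. By Lemma~\ref{lem:double}(ii), every piece $P$ of round $i$ is therefore disjoint from $A_{i+1}$ and has $\mu_i(P)\le2^i/2$. In particular $P\neq X$, so the recursion terminates. The sets $D_i$ and the pieces partition $X$. By induction on $i$, the set $A_{i+1}$ is a union of SCCs of $X\setminus(D_0\cup\cdots\cup D_i)$, and each piece of round $i$ is one such SCC.

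We prove the depth bound by induction on $|X|$. Let $i$ be the index with $v\in A_i\setminus A_{i+1}$, and let $D=D_0\cup\cdots\cup D_i$. This set is an initial segment of $\rho$, and
\[
c(D)\le86\,(2^{i+1}-1)<688\cdot\frac{2^i}{4}.
\]
If $v\in D_i$, then all ancestors of $v$ lie in $D$, and the claim follows from $\Phi_X(v)\ge\frac34\cdot2^i$. Otherwise $v$ lies in a piece $P$ of round $i$. Using Observation~\ref{obs:basic}(c), the induction hypothesis and Observation~\ref{obs:share}, in this order, we get
\[
d_\rho^X(v)\le c(D)+d_\rho^P(v)\le688\Big(\frac{2^i}{4}+\Phi_P(v)\Big)\le688\,\Phi_X(v).\qedhere
\]
\end{proof}

\paragraph*{Running time.}
We run the procedure on every SCC of $G$. The sets on which it is called are distinct and form a laminar family, so there are $O(n)$ calls. Each call applies Lemma~\ref{lem:double} $O(\log c(V))$ times. All measures take values that are integer multiples of $1/N$ of magnitude $O(c(V))$. The total time is therefore polynomial in $n$, $N$ and $\log c(V)$. Theorem~\ref{thm:round} follows.

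\section{Computing a tree of small height}
\label{sec:approx}

Assume that an $\alpha$-separator routine is available, and put $\kappa=\alpha/(\gamma(1-\beta))=O(\alpha)$. We first handle the average depth, following~\cite{CC17,Szy25}.

\begin{lemma}
\label{lem:average}
Given weights $w:V\to\{1,\ldots,2n\}$, one can compute with at most $n$ calls to the routine an ordering $\pi$ such that $\sum_v w(v)\,d_\pi(v)\le\kappa\,h\,w(V)$.
\end{lemma}

\begin{proof}
We order each SCC of $G$ recursively. For a strongly connected set $X$, let $Z_X$ be the separator returned by the routine. We list $Z_X$ first, and then recurse on the SCCs of $X\setminus Z_X$. The sets $Z_X$ are nonempty and pairwise disjoint, so there are at most $n$ calls. Let $\mathcal{X}$ be the family of sets on which the routine is called. By Observation~\ref{obs:basic}(c), each ancestor of $v$ lies in $Z_X$ for some $X\in\mathcal{X}$ that contains $v$. Hence
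\[
\sum_v w(v)\,d_\pi(v)\le\sum_{X\in\mathcal{X}}w(X)\,c(Z_X).
\]

Let $\sigma$ be an ordering of height $h$, and let $s_u$ be the weight of the subtree of $u$ in $\dectree_\sigma(V)$. For $X\in\mathcal{X}$, the set $U=\{u\in V:s_u>\gamma\,w(X)\}$ is ancestor-closed in this tree. By Observation~\ref{obs:basic}(a), every SCC of $V\setminus U$ has weight at most $\gamma\,w(X)$. So $U\cap X$ is a $\gamma$-balanced separator of $X$, and $c(Z_X)\le\alpha\,c(U\cap X)$. Exchanging the order of summation gives
\[
\sum_{X\in\mathcal{X}}w(X)\,c(Z_X)\le\alpha\sum_{u\in V}c(u)\sum_{\substack{X\in\mathcal{X}:\ u\in X,\\ w(X)<s_u/\gamma}}w(X).
\]
The sets of $\mathcal{X}$ that contain $u$ form a chain, in which each weight is at most $\beta$ times the previous one. Thus the inner sum is at most $s_u/(\gamma(1-\beta))$. Finally, $\sum_u c(u)s_u=\sum_v w(v)\,d_\sigma(v)\le h\,w(V)$.
\end{proof}

Next we repeatedly raise the weights of the vertices that have been deep so far.

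\begin{lemma}
\label{lem:mwu}
Let $N=\lceil n\log n\rceil$. With $N$ applications of Lemma~\ref{lem:average}, one can compute orderings $\pi_1,\ldots,\pi_N$ such that $\frac1N\sum_{t=1}^N d_{\pi_t}(v)\le(1+6\kappa)h$ for every $v\in V$.
\end{lemma}

\begin{proof}
Let $C=c(V)$. Every depth is at most $C$. Also $C\le nh$, because $c(v)\le h$ for all $v$. After $t\ge0$ orderings have been chosen, define
\[
\ell_t(v)=\frac1C\sum_{s=1}^{t}d_{\pi_s}(v),\qquad \Psi_t=\sum_{v\in V}2^{\ell_t(v)}.
\]
We round the terms of $\Psi_t$ to small integers. Let $M=\max_v\lfloor\ell_t(v)\rfloor$, and set
\[
q(v)=2^{\lfloor\ell_t(v)\rfloor-M+\lceil\log n\rceil},\qquad w(v)=\max\{q(v),1\}\in\{1,\ldots,2n\}.
\]
Since $q(V)\ge n$, we have $w(V)\le2q(V)$. Consequently
\[
\frac{2^{\ell_t(v)}}{\Psi_t}\le\frac{2q(v)}{q(V)}\le\frac{4w(v)}{w(V)}.
\]
Let $\pi_{t+1}$ be the ordering that Lemma~\ref{lem:average} gives for $w$. As $2^y\le1+y$ for $y\in[0,1]$,
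\[
\Psi_{t+1}\le\Psi_t+\frac1C\sum_v2^{\ell_t(v)}d_{\pi_{t+1}}(v)\le\Psi_t\Big(1+\frac{4\kappa h}{C}\Big).
\]
Since $\Psi_0=n$, we get $\ell_N(v)\le\log\Psi_N\le\log n+6\kappa hN/C$. Multiplying by $C/N$ and using $C\log n\le hN$ proves the lemma.
\end{proof}

Applying Theorem~\ref{thm:round} to these $N$ orderings gives an SCC-tree of height at most $688(1+6\kappa)h=O(\alpha h)$. This completes the proof of Theorem~\ref{thm:main}.

It remains to supply separator routines. Balance can be checked in linear time, so a randomized routine can be repeated until all of our polynomially many calls succeed with high probability.

\subsection{General graphs}

\paragraph*{Arbitrary costs.}
We use the following result on directed sparsest cuts.

\begin{theorem}[\cite{ACMM05}]
\label{thm:acmm}
Let $H$ be a digraph with $p$ vertices and edge capacities. The \emph{sparsity} of a nonempty proper subset $Y$ of $V(H)$ is the capacity of the edges that leave $Y$, divided by $\min\{|Y|,p-|Y|\}$. A set whose sparsity is within a factor $O(\sqrt{\log p})$ of the minimum can be found in randomized polynomial time.
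\end{theorem}

The theorem extends to polynomially bounded positive integer vertex weights. A vertex of weight $j$ receives $j-1$ new leaves, joined to it in both directions by edges of infinite capacity. Here ``infinite'' means large enough that no approximate solution cuts the edge. The next reduction is standard, and we include it for completeness.

\begin{lemma}
\label{lem:acmm}
Every digraph with vertex costs has a randomized polynomial-time $O(\sqrt{\log n})$-separator routine, with $\gamma=1/4$ and $\beta=3/4$.
\end{lemma}

\begin{proof}
Let $W=w(X)$, and let $Z^*$ be a $\frac14$-balanced separator of minimum cost $s$. We first delete all vertices of weight greater than $W/4$. They belong to $Z^*$, so this costs at most $s$.

While some SCC $K$ of the remaining vertices has $w(K)>3W/4$, we proceed as follows. Form a digraph $H$ with two copies $v_{\rm in},v_{\rm out}$ of each $v\in K$, both of weight $w(v)$. Add an edge $(v_{\rm in},v_{\rm out})$ of capacity $c(v)$ for each $v\in K$, and an edge $(u_{\rm out},v_{\rm in})$ of infinite capacity for each edge $(u,v)$ of $G[K]$. Find a set $Y$ whose weighted sparsity is within $\alpha_0=O(\sqrt{\log n})$ of the minimum. Delete the set $Z=\{v\in K:v_{\rm in}\in Y,\ v_{\rm out}\notin Y\}$. Its cost is the capacity leaving $Y$, and it is nonempty because $H$ is strongly connected.

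We claim that the minimum sparsity in $H$ is at most $2s/W$. Start from the set $\{v_{\rm in}:v\in Z^*\cap K\}$. Add both copies of the vertices of the SCCs of $K\setminus Z^*$, one SCC at a time, in reverse topological order. The capacity that leaves the set is always at most $s$. The weight of the set grows from at most $w(K)$ to at least $w(K)$, in steps of at most $W/2<2w(K)/3$. So at some moment the set and its complement both have weight at least $2w(K)/3>W/2$. This proves the claim.

Let $K'$ be the SCC of $K\setminus Z$ of weight greater than $3W/4$, or $\emptyset$ if there is none. If $K'\ne\emptyset$, then $|K'|\ge2$, so the copies of its vertices induce a strongly connected subgraph of $H$. No edge of this subgraph leaves $Y$, so these copies all lie on one side of $Y$. In either case the lighter side has weight at most $2(w(K)-w(K'))$. Hence
\[
c(Z)\le\alpha_0\cdot\frac{2s}{W}\cdot2\big(w(K)-w(K')\big).
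\]
These bounds telescope, and the total cost is at most $(1+4\alpha_0)s$.
\end{proof}

With Theorem~\ref{thm:main}, this proves the second statement of Corollary~\ref{cor:general}.

\paragraph*{Unit costs.}
Here we use the following known bicriteria algorithms.

\begin{theorem}
\label{thm:known}
For each item below there are constants $\beta,\gamma\in(0,1)$ such that the following holds. Given a digraph with $p$ vertices, unit weights and unit costs, which has a $\gamma$-balanced separator of size at most $k$, one can find with constant probability a $\beta$-balanced separator
\begin{enumerate}
\item[(a)] of size $O(k\sqrt{\log(k+1)})$, in polynomial time (\cite{ALLS25}; for undirected graphs \cite{FHL08});
\item[(b)] of size $O(k)$, in time $2^{O(k)}p^{O(1)}$ (\cite{ALLS25}; for undirected graphs \cite{FM06});
\item[(c)] of size $O(k)$, in polynomial time, if the graph is undirected and excludes a fixed clique as a minor (\cite{FHL08}).
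\end{enumerate}
\end{theorem}

We find a suitable $k$ by trying $k=1,2,\ldots$. Weights are simulated as follows. If $w(X)<1/\gamma$, we use exhaustive search. Otherwise, form a digraph $G'$ with $w(X)\le2n^2$ vertices by attaching $w(v)-1$ leaves to each vertex $v$ of $G[X]$, with edges in both directions. A $\gamma$-balanced separator of $(X,w)$ is also $\gamma$-balanced in $G'$.

Conversely, take a $\beta$-balanced separator $Z'$ of $G'$, and replace each leaf in it by the vertex to which that leaf is attached. The result is a set $Z\subseteq X$ with $|Z|\le|Z'|$. Every SCC of $X\setminus Z$, together with its leaves, lies in one SCC of $G'-Z'$. So $Z$ is $\beta$-balanced for $(X,w)$.

By Observation~\ref{obs:sep}, only values $k\le h/\gamma$ are needed. Thus (a) gives a polynomial-time routine with $\alpha=O(\sqrt{\log(h+1)})$. This completes the proof of Corollary~\ref{cor:general}. Similarly, (b) gives a routine with $\alpha=O(1)$ and running time $2^{O(h)}n^{O(1)}$, which proves Corollary~\ref{cor:fpt}. The ratios carry over to the cycle rank $h-1$, since $h\le2(h-1)$ unless $G$ is acyclic, in which case every SCC-tree is optimal.

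\subsection{Special graph classes}

We now prove the three parts of Corollary~\ref{cor:classes}.

\paragraph*{Planar and minor-free graphs.}
A graph that excludes a fixed minor excludes $K_r$ for some fixed $r\ge3$. This property is preserved by taking induced subgraphs and attaching leaves. So Theorem~\ref{thm:known}(c) provides a routine with $\alpha=O(1)$.

\paragraph*{Digraphs of bounded treewidth.}
If the underlying graph has treewidth $t$, then every induced subgraph has a $\frac12$-balanced separator of size at most $t+1$. Hence $h\le(t+1)(\log n+1)$, and the algorithm of Corollary~\ref{cor:fpt} runs in time $n^{O(t+1)}$. Its ratio does not depend on $t$.

\paragraph*{Trees with costs.}
Here $\sep_{1/2}(X,w)$ can be computed exactly. Root the tree $G[X]$ arbitrarily. For each vertex $v$ and each integer $0\le j\le w(X)/2$, compute the cheapest deletion set in the subtree of $v$ such that all remaining components have weight at most $w(X)/2$, and the component of $v$ has weight $j$. The value $j=0$ means that $v$ is deleted. The tables of the children are combined one at a time, as in the knapsack problem. Since $w(X)\le2n^2$, this takes polynomial time and gives a routine with $\alpha=1$.

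\section{Concluding remarks}

Up to a constant factor, minimizing the height of an SCC-tree is no harder than finding balanced separators. Any future improvement for separators therefore carries over to cycle rank and treedepth.

The proof also identifies a lower bound that is always tight up to a constant. By the minimax theorem and Theorem~\ref{thm:round}, every digraph has a probability distribution on its vertices under which every SCC-tree has average depth at least $h/688$.

We have not optimized the constants or the polynomial running time, and we have not implemented the algorithm. It would be interesting to see whether reweighting and merging can improve the heuristics of~\cite{GKT23} in practice. Another open question is whether Theorem~\ref{thm:round} has an analogue for pathwidth and cutwidth.

\end{document}
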